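\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\Pb}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\nc}{\nleftrightarrow}
\DeclareMathOperator{\Cov}{Cov}

\title{Counting and sampling spanning forests in polylogarithmic parallel time, with application to planar network reliability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Spanning trees can be counted and sampled in polylogarithmic time with polynomially many processors. Counting unrooted spanning forests is \#P-hard, and the known approximation schemes for general graphs run a sequential Markov chain. We prove that approximate counting and approximate sampling of spanning forests are in RNC, for all graphs and all positive edge weights. The proof expresses connection probabilities through a loop-erased random walk which sometimes retracts its last step. The tip of this walk is not a Markov chain, but we show that $T$ steps can still be computed in parallel time $O(\log^2(nT))$ on a graph with $n$ vertices. As applications, we obtain RNC algorithms for forests with a prescribed number of trees, for the Tutte polynomial on the half-line $\{(x,1):x\geq 1\}$, and for all-terminal reliability of planar networks.
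\end{abstract}

\tableofcontents

\section{Introduction}

Let $G=(V,E)$ be a finite graph with $n$ vertices and $m\geq 1$ edges. A \emph{spanning forest} of $G$ is a set of edges $F\subset E$ containing no cycle. The connected components of $(V,F)$ are its \emph{trees}, and there are $k(F)=n-|F|$ of them. Given edge weights $w:E\to\R_{>0}$ and a weight $y>0$ per tree, the \emph{arboreal gas} and its \emph{partition function} are
\begin{equation}\label{eq:model}
\Pb_{w,y}(F)=\frac{w(F)\,y^{k(F)}}{Z(w,y)},\qquad Z(w,y)=\sum_F w(F)\,y^{k(F)},\qquad w(F)=\prod_{e\in F}w_e.
\end{equation}
When all weights equal $1$, this is the uniform measure on forests. We refer to \cite{BCHS} for the statistical mechanics of the model.

The parallel complexity of spanning \emph{trees} is well understood. They are counted by a determinant, which can be evaluated in NC \cite{Csanky}, that is, in polylogarithmic time with polynomially many processors. They can be sampled in the randomized class RNC \cite{Teng,AHSS}. The same holds for \emph{rooted} forests, which are the spanning trees of a graph with one more vertex.

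The trees in \eqref{eq:model} have no roots, and this changes the problem. Computing $Z$ is \#P-hard \cite{JVW}. Annan \cite{Annan} gave an approximation scheme for dense graphs, and the general case was settled twenty-five years later by Anari, Liu, Oveis Gharan and Vinzant \cite{ALOV2}. Forests can now be sampled in nearly linear time \cite{ALOVV}. The algorithms for general graphs exchange one edge at a time, and each exchange depends on the earlier ones through the connectivity of the whole forest.

The question of which sampling problems are in RNC goes back to Mulmuley, Vazirani and Vazirani \cite{MVV}, and several general methods are now available. Single-site dynamics can be simulated in parallel under a Dobrushin-type condition \cite{LiuYin}, which acyclicity does not satisfy on general graphs. Sampling reduces to weighted counting when covariances are bounded \cite{AHLVXY,ACV}, and counting reduces to sampling \cite{HKLYZ}. For forests, these reductions only lead from one of the two problems to the other. To our knowledge, neither was known to be in RNC. We prove that both are.

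\subsection{General results}

The weights are positive rationals written in binary, so they may be exponentially large or small. Given an accuracy $\eps\in(0,1/2)$, we denote by $N$ the length of the input plus $1/\eps$.

\begin{Thm}\label{thm:main}
There are randomized parallel algorithms with $N^{O(1)}$ processors which, given $(G,w,y,\eps)$,
\begin{enumerate}[label=(\roman*)]
\item return in time $O(\log^2N)$ a number which lies in $[e^{-\eps}Z(w,y),e^{\eps}Z(w,y)]$ with probability at least $1-\eps$;
\item return in time $O(\log^3N)$ a random set of edges whose law is within total variation distance $\eps$ of $\Pb_{w,y}$.
\end{enumerate}
\end{Thm}

The proof uses a variant of the loop-erased walk of Wilson's algorithm \cite{Wilson}, which we call the \emph{retracting walk}. Its state is a self-avoiding path. The tip crosses an edge $e$ at rate $w_e$, and loops are erased as they appear. In addition, at rate $y$ the last vertex of the path is removed. Proposition~\ref{prop:walk} states that the walk started at $u$ becomes empty before reaching $s$ with probability $\Pb_{w,y}(u\nc s)$, where $u\nc s$ means that $u$ and $s$ lie in different trees.

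An ordinary random walk is simulated in parallel by composing random maps from $V$ to $V$ \cite{Teng}. This does not apply here, because a retraction sends the tip to a vertex determined by the past. Our main contribution is the following deterministic statement (see Theorem~\ref{thm:simulation} for its precise form).

\begin{Thm}\label{thm:simulation:intro}
Given the random instructions which drive it, the first $T$ steps of the retracting walk can be computed in time $O(\log^2(nT))$ with $(nT)^{O(1)}$ processors.
\end{Thm}

\begin{Rem}
\leavevmode
\begin{itemize}
\item The proof is modelled on the parallel simulation of pushdown automata \cite{Ruzzo,KleinReif}. The walk is not such an automaton, since it searches its whole stack at every step. The argument survives because a successful search always cuts the stack down to the place where it succeeded.
\item The passage from edge probabilities to samples is the parallel form of stochastic localization due to \cite{AHLVXY,ACV}. We include a proof of the version that we need.
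\end{itemize}
\end{Rem}

\subsection{Applications}

In the next two statements, \emph{counting} and \emph{sampling} are meant as in Theorem~\ref{thm:main}, with $N^{O(1)}$ processors and time $O(\log^3N)$.

\paragraph{Forests with a given number of trees.} The bases of the truncations of a graphic matroid are the forests with a fixed number of edges.

\begin{Cor}\label{cor:fixed}
Given $(G,w)$ and an integer $j$ such that $G$ has a forest with $j$ edges, the forests with exactly $j$ edges, weighted by $w$, can be counted and sampled. The Tutte polynomial $T_G(x,1)$ can be approximated in the same sense for every rational $x\geq1$.
\end{Cor}

\paragraph{Network reliability.} Suppose that each edge $e$ of a connected graph fails independently with probability $q_e\in(0,1)$. The \emph{all-terminal reliability} is the probability that the surviving edges connect all vertices. It can be exponentially small, and computing it is \#P-hard even for planar graphs \cite{Vertigan}. Guo and Jerrum \cite{GuoJerrum} gave a sequential approximation scheme based on the cluster popping of \cite{GorodezkyPak}.

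\begin{Cor}\label{cor:reliability}
For connected planar graphs with arbitrary rational failure probabilities, the all-terminal reliability can be approximated within a factor $e^{\pm\eps}$, and the surviving subgraph conditioned on being connected can be sampled.
\end{Cor}

\subsection{Perspectives}

We have not tried to reduce the number of processors, which is a polynomial of large degree. Whether nearly linear work is compatible with polylogarithmic time remains open.

Our argument uses the fact that two vertices of a tree are joined by a unique path. For this reason it does not cover the reliability of non-planar networks, nor the random cluster model with $0<q<1$.

\subsection{Organization of the paper}

\begin{itemize}
\item Section~\ref{sec:prelim} fixes notation and states the results that we quote.
\item Section~\ref{sec:walk} relates forests to the retracting walk.
\item Section~\ref{sec:simulation} simulates this walk in parallel.
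\item Section~\ref{sec:algorithms} proves Theorem~\ref{thm:main}.
\item Section~\ref{sec:applications} proves the two corollaries.
\item Appendix~\ref{app:weights} contains the estimate used to handle weights of very different sizes.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{First definitions}

\paragraph{Graphs and forests.} Multiple edges are allowed. Loops belong to no forest, so we delete them. For $v\neq x$, let $w_{vx}$ be the total weight of the edges joining $v$ and $x$, and let $d(v)=\sum_{x\neq v}w_{vx}$. We write $X\in\{0,1\}^E$ for the indicator vector of the random forest, and $p_e=\Pb_{w,y}(e\in F)$.

Multiplying $w$ and $y$ by the same constant $c$ preserves $\Pb_{w,y}$ and multiplies $Z$ by $c^n$. If $e$ has endpoints $u$ and $s$, then removing $e$ is a bijection from the forests containing $e$ to the forests in which $u\nc s$. Hence
\begin{equation}\label{eq:edge}
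p_e=\frac{w_e}{y}\,\Pb_{w,y}(u\nc s).
\end{equation}

\paragraph{Paths.} A \emph{path} is a finite sequence $\gamma=(\gamma_1,\dots,\gamma_k)$ of distinct vertices, possibly empty. Its \emph{tip} is $\gamma_k$ and its weight is $w(\gamma)=\prod_{i<k}w_{\gamma_i\gamma_{i+1}}$. For $0\leq i\leq k$, the \emph{prefix} $\gamma[i]$ consists of its first $i$ vertices. Concatenation is denoted by a dot.

\paragraph{Model of computation.} We use a concurrent-read, exclusive-write parallel machine with fair random bits. With $N^{O(1)}$ processors, the following take time $O(\log^2N)$: arithmetic on numbers with $N^{O(1)}$ bits, sums of $N^{O(1)}$ such numbers, and approximations of their logarithms and of $e^\theta$ for $|\theta|\leq N^{O(1)}$, up to accuracy $N^{-O(1)}$ (relative accuracy in the case of $e^\theta$).

\subsection{Spanning trees and log-concavity}

The first result that we quote is due to Kirchhoff and to Burton and Pemantle \cite{BurtonPemantle}. See also Chapter 4 of \cite{LyonsPeres}.

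\begin{Thm}\label{thm:transfer}
Let $\mathcal T$ be a random spanning tree of a connected graph, with law proportional to $w(\mathcal T)$, and regard the weights as conductances. Let $Y(e,f)$ be the potential difference across $e$ when a unit current flows between the endpoints of $f$. Then $\Pb(e\in\mathcal T)=w_e|Y(e,e)|$, and for $e\neq f$,
\[
\Cov\big(\one_{e\in\mathcal T},\one_{f\in\mathcal T}\big)=-w_ew_fY(e,f)^2.
\]
\end{Thm}

The second is a consequence of the complete log-concavity of the homogenized independent set polynomial of a matroid \cite{ALOV3,BrandenHuh}.

\begin{Thm}\label{thm:logconcave}
The function $w\mapsto\log Z(w,1)$ is concave on $\R_{>0}^E$. For every $w$, the sequence $a_j=\sum_{|F|=j}w(F)$ satisfies $a_j^2\geq a_{j-1}a_{j+1}$.
\end{Thm}

For $\theta\in\R^E$, let $p(\theta)\in[0,1]^E$ be the mean of $X$ for the weights $(w_ee^{\theta_e})_{e\in E}$ and $y=1$. The Jacobian of $p$ is the covariance matrix of $X$ for these weights. Since
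\[
w_ew_f\,\partial_{w_e}\partial_{w_f}\log Z=\Cov(X_e,X_f)-\one_{e=f}\,p_e,
\]
Theorem~\ref{thm:logconcave} gives $0\preceq\Cov(X)\preceq I$ for all weights. Therefore, in Euclidean norm,
\begin{equation}\label{eq:lipschitz}
\forall\,\theta,\theta'\in\R^E,\qquad |p(\theta)-p(\theta')|\leq|\theta-\theta'|.
\end{equation}

\section{From spanning forests to the retracting walk}\label{sec:walk}

\subsection{Definition and statement}

An \emph{instruction} is an element of $V\cup\{\dagger\}$. It acts on a non-empty path $\gamma=(\gamma_1,\dots,\gamma_k)$ by
\begin{equation}\label{eq:action}
\gamma*\xi=
\begin{cases}
\gamma\cdot(\xi)&\text{if }\xi\in V\setminus\gamma,\\
\gamma[i]&\text{if }\xi=\gamma_i,\\
\gamma[k-1]&\text{if }\xi=\dagger.
\end{cases}
\end{equation}
A \emph{table} is a family of instructions $\xi_t(v)$ indexed by times $t\geq0$ and vertices $v$. A \emph{trajectory} of the table is a sequence of paths such that $\Gamma_{t+1}=\Gamma_t*\xi_t(v)$ when $\Gamma_t$ has tip $v$, and $\Gamma_{t+1}=\emptyset$ when $\Gamma_t=\emptyset$.

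\begin{Def}\label{def:walk}
Let $D=y+\sum_ew_e$. Choose the entries of the table independently, with
\[
\Pb(\xi_t(v)=x)=\frac{w_{vx}}{D}\quad(x\neq v),\qquad
\Pb(\xi_t(v)=\dagger)=\frac yD,\qquad
\Pb(\xi_t(v)=v)=1-\frac{d(v)+y}{D}.
\]
The \emph{retracting walk} started at $u$ is the trajectory with $\Gamma_0=(u)$.
\end{Def}

This is a Markov chain on paths. Fix $s\neq u$, and let $\tau$ be the first time at which $\Gamma_t$ is empty or has tip $s$.

\begin{Prop}\label{prop:walk}
We have $\Pb(\Gamma_\tau=\emptyset)=\Pb_{w,y}(u\nc s)$ and $\E[\tau]\leq nD/y$.
\end{Prop}

\begin{Rem}
The rule \eqref{eq:action} can be read from the fermionic formula of Caracciolo, Jacobsen, Saleur, Sokal and Sportiello \cite{CJSSS}. If $L$ is the weighted Laplacian, that formula amounts to
\[
Z(w,y)=\sum_{M\text{ matching}}(-y)^{|M|}\,w(M)\,\det(L+yI)_{V\setminus V(M)}.
\]
Compared with the cycle expansion of $\det(L+yI)$, a cycle of length two gets weight $w_{vx}(w_{vx}+y)$ in place of $w_{vx}^2$: a step can be undone either by the reverse step or by a retraction. We do not use the formula. The proof below is a direct version of the Green function computation for loop-erased walks, for which see \cite{Marchal}.
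\end{Rem}

\subsection{Proof of Proposition~\ref{prop:walk}}

Replacing parallel edges by one edge of the same total weight changes neither side, so we assume that $G$ is simple.

For non-empty $S\subset V$, an \emph{$S$-forest} is a forest in which the vertices of $S$ lie in distinct trees. A tree containing no vertex of $S$ is \emph{free}. We give an $S$-forest the weight $w(F)\,y^{k(F)-|S|}$, with one factor $y$ per free tree. Let $Z_S$ be the total weight of the $S$-forests, and $Z_S[A]$ the total weight of those with a property $A$. In particular,
\begin{equation}\label{eq:ratio}
\frac{y\,Z_{\{u,s\}}}{Z_{\{s\}}}=\Pb_{w,y}(u\nc s).
\end{equation}

\begin{Lem}\label{lem:identities}
Let $v\in S$ with $|S|\geq2$. For every $x\in V$,
\begin{equation}\label{eq:branch}
Z_S[x\leftrightarrow v]=\sum_{\eta:v\to x}w(\eta)\,Z_{S\cup\eta},
\end{equation}
where $\eta$ ranges over the paths from $v$ to $x$ which meet $S$ only at $v$. Moreover,
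\begin{equation}\label{eq:balance}
(d(v)+y)\,Z_S=Z_{S\setminus\{v\}}+y\sum_{x\notin S}w_{vx}\,Z_{S\cup\{x\}}+\sum_{x\notin S}w_{vx}\,Z_S[x\leftrightarrow v].
\end{equation}
\end{Lem}

\begin{proof}
In an $S$-forest with $x\leftrightarrow v$ there is a unique path $\eta$ from $v$ to $x$, and it meets $S$ only at $v$. Removing the edges of $\eta$ is a bijection from the $S$-forests containing $\eta$ to the $(S\cup\eta)$-forests. It preserves the free trees. This proves \eqref{eq:branch}.

Let $S'=S\setminus\{v\}$ and consider an $S'$-forest. If the tree of $v$ is free, it is an $S$-forest, and these forests contribute $yZ_S$ to $Z_{S'}$. Otherwise, let $vx$ be the first edge of the path from $v$ to $S'$. Removing this edge gives an $S$-forest in which $x\leftrightarrow S'$, and this operation can be reversed. Hence
\begin{equation}\label{eq:first:edge}
Z_{S'}=yZ_S+\sum_{x\neq v}w_{vx}\,Z_S[x\leftrightarrow S'].
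\end{equation}
In an $S$-forest, a vertex $x\neq v$ is connected to $S'$, or is connected to $v$, or lies in a free tree. The last two cases require $x\notin S$. The $S$-forests in which $x$ lies in a free tree are exactly the $(S\cup\{x\})$-forests. Thus
\[
Z_S=Z_S[x\leftrightarrow S']+\one_{x\notin S}\big(Z_S[x\leftrightarrow v]+yZ_{S\cup\{x\}}\big).
\]
Multiplying by $w_{vx}$, summing over $x\neq v$ and using \eqref{eq:first:edge} gives \eqref{eq:balance}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:walk}]
Let $\Omega$ be the finite set of paths which start at $u$ and avoid $s$, and let $Q$ be the restriction of the transition matrix to $\Omega$. From any state, $n$ successive retractions lead out of $\Omega$. So $I-Q$ is invertible, and the expected number of visits to $\gamma$ before time $\tau$ is the unique solution $g$ of
\begin{equation}\label{eq:green}
\forall\,\gamma\in\Omega,\qquad g(\gamma)=\one_{\gamma=(u)}+\sum_{\gamma'\in\Omega}g(\gamma')\,Q(\gamma',\gamma).
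\end{equation}
We claim that this solution is
\[
g(\gamma)=D\,w(\gamma)\,\frac{Z_{\gamma\cup\{s\}}}{Z_{\{s\}}}.
\]
Let $\gamma\in\Omega$ have $k$ vertices and tip $v$, let $S=\gamma\cup\{s\}$, and put $c=w(\gamma)/Z_{\{s\}}$. We evaluate the terms of \eqref{eq:green} for this choice of $g$.
\begin{itemize}
\item The term $\gamma'=\gamma$, moved to the left-hand side, leaves $g(\gamma)(d(v)+y)/D=c\,(d(v)+y)Z_S$ there.
\item If $k\geq2$, the step from $\gamma[k-1]$ contributes $c\,Z_{S\setminus\{v\}}$. If $k=1$, the indicator contributes $1$, which also equals $c\,Z_{S\setminus\{v\}}$.
\item Retractions from the paths $\gamma\cdot(x)$ contribute $c\,y\sum_{x\notin S}w_{vx}Z_{S\cup\{x\}}$.
\item A strict extension of $\gamma$ with tip $x$ returns to $\gamma$ by erasing a loop with probability $w_{vx}/D$. By \eqref{eq:branch}, these transitions contribute $c\sum_{x\notin S}w_{vx}Z_S[x\leftrightarrow v]$.
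\end{itemize}
There is no other way of entering $\gamma$. So \eqref{eq:green} is \eqref{eq:balance} multiplied by $c$, and the claim holds.

The walk can only become empty by a retraction from $(u)$. By \eqref{eq:ratio},
\[
\Pb(\Gamma_\tau=\emptyset)=\frac yD\,g\big((u)\big)=\Pb_{w,y}(u\nc s).
\]
Finally, \eqref{eq:branch} with $S=\{u,s\}$ and $v=u$ gives
\[
\E[\tau]=\sum_{\gamma\in\Omega}g(\gamma)=\frac{D}{Z_{\{s\}}}\sum_{x\in V}Z_{\{u,s\}}[x\leftrightarrow u]\leq nD\,\frac{Z_{\{u,s\}}}{Z_{\{s\}}}\leq\frac{nD}{y}.\qedhere
\]
\end{proof}

\section{Parallel simulation of the retracting walk}\label{sec:simulation}

In this section the table is fixed and arbitrary. We denote by $(\Gamma^{t,v}_r)_{r\geq t}$ the trajectory which equals $(v)$ at time $t$.

\begin{Thm}\label{thm:simulation}
Given the instructions $\xi_t(v)$ for $0\leq t<T$ and $v\in V$, all the paths $\Gamma^{t,v}_r$ with $0\leq t\leq r\leq T$ can be computed deterministically in time $O(\log^2(nT))$ with $(nT)^{O(1)}$ processors.
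\end{Thm}

There are exponentially many possible initial paths, so we cannot tabulate the trajectories of all of them. The following lemma expresses each one in terms of the polynomially many trajectories $\Gamma^{t,v}$.

\begin{Lem}\label{lem:restart}
Let $(B_r)_{r\geq t}$ be a trajectory with $B_t=\beta=(\beta_1,\dots,\beta_i)$ and $i\geq1$. Let $\sigma\in(t,\infty]$ be the first time at which $\Gamma^{t,\beta_i}$ is empty or has its tip in $\beta[i-1]$. Then
\begin{equation}\label{eq:restart}
\forall\,t\leq r<\sigma,\qquad B_r=\beta[i-1]\cdot\Gamma^{t,\beta_i}_r.
\end{equation}
If $\sigma$ is finite, then $B_\sigma=\beta[i']$, where $i'=i-1$ if $\Gamma^{t,\beta_i}_\sigma$ is empty, and $\beta_{i'}$ is the tip of $\Gamma^{t,\beta_i}_\sigma$ otherwise. In both cases $i'<i$.
\end{Lem}

\begin{proof}
Write $\Gamma_r=\Gamma^{t,\beta_i}_r$. Equation~\eqref{eq:restart} holds for $r=t$. Suppose that it holds for some $r<\sigma$. Then $\Gamma_r$ is non-empty and disjoint from $\beta[i-1]$, and it has the same tip as $B_r$. The two paths therefore receive the same instruction $\xi$. There are four cases.
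\begin{itemize}
\item If $\xi\in V\setminus\beta[i-1]$, both paths append $\xi$, or both erase the same loop.
\item If $\xi=\dagger$ and $\Gamma_r$ has at least two vertices, both paths lose their tip.
\item If $\xi=\dagger$ and $\Gamma_r$ has one vertex, then $\Gamma_{r+1}=\emptyset$ and $B_{r+1}=\beta[i-1]$.
\item If $\xi=\beta_{i'}$ with $i'<i$, then $\Gamma_{r+1}$ has tip $\beta_{i'}$ and $B_{r+1}=\beta[i']$.
\end{itemize}
In the first two cases, $r+1<\sigma$ and \eqref{eq:restart} holds at time $r+1$. In the last two, $r+1=\sigma$ and $B_\sigma$ is as stated.
\end{proof}

The point is that at time $\sigma$ everything built since time $t$ has been erased. The new state is a prefix of the old path, so a single integer describes it.

\begin{proof}[Proof of Theorem~\ref{thm:simulation}]
Extending the table arbitrarily, we assume that $T$ is a power of two. The \emph{blocks of level $\ell$} are the intervals $[j2^\ell,(j+1)2^\ell]\subset[0,T]$. After round $\ell$, we will know $\Gamma^{t,v}_r$ for all $v$ and all $t\leq r$ in a common block of level $\ell$. For $\ell=0$, this requires one application of \eqref{eq:action}.

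Consider a block $[a,b]$ of level $\ell+1$, with midpoint $c$. The missing paths are those with $t<c<r$. We treat all blocks and all pairs $(t,v)$ with $a\leq t<c$ in parallel. The path $\beta=\Gamma^{t,v}_c$ is known. Let $k\leq n$ be its number of vertices. We must follow the trajectory which equals $\beta$ at time $c$, up to time $b$.

\emph{First step: all possible restarts.} We define a map $\Phi$ from $\{0,\dots,k\}\times\{c,\dots,b\}$ to itself. For $i\geq1$, apply Lemma~\ref{lem:restart} to the path $\beta[i]$ at time $t'$. If $\sigma\leq b$, set $\Phi(i,t')=(i',\sigma)$. If $\sigma>b$, or if $i=0$, set $\Phi(i,t')=(i,t')$.

The value $\Phi(i,t')$ depends only on $\beta$ and on the paths $\Gamma^{t',\beta_i}_r$ with $t'\leq r\leq b$. These are known, because $[c,b]$ is a block of level $\ell$. Testing all $r$ in parallel and taking a minimum, we compute the whole map $\Phi$ in time $O(\log(nT))$.

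\emph{Second step: the actual restarts.} Let $(i_j,t_j)=\Phi^j(k,c)$. The first coordinate strictly decreases until a fixed point is reached, so this sequence is constant from $j=n$ on. By pointer jumping, we compute it for all $j\leq n$ in time $O(\log(nT))$. Lemma~\ref{lem:restart} and induction on $j$ give
\[
\Gamma^{t,v}_{t_j}=\beta[i_j].
\]

\emph{Third step: the remaining times.} For $r\in[c,b]$, let $j\leq n$ be the largest index with $t_j\leq r$. If $i_j=0$, then $\Gamma^{t,v}_r$ is empty. Otherwise, $r$ precedes the time $\sigma$ attached to $(i_j,t_j)$, and \eqref{eq:restart} gives
\[
\Gamma^{t,v}_r=\beta[i_j-1]\cdot\Gamma^{t_j,\beta_{i_j}}_r.
\]
The right-hand side is known.

Each round takes time $O(\log(nT))$ with $(nT)^{O(1)}$ processors, and there are $1+\log_2T$ rounds.
\end{proof}

\section{From the retracting walk to counting and sampling}\label{sec:algorithms}

\subsection{Edge probabilities}

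Proposition~\ref{prop:walk} bounds the length of the walk by a polynomial only when $D/y$ is polynomially bounded. The next lemma, proved in Appendix~\ref{app:weights}, lets us reduce to that case separately for each edge.

\begin{Lem}\label{lem:weights}
For all weights $(w,y)$ and all edges $e\neq f$,
\[
\left|\frac{\partial p_e}{\partial y}\right|\leq\frac{n^2}{w_e},\qquad
\left|\frac{\partial p_e}{\partial w_f}\right|\leq\frac{w_e+ny}{w_f^2}.
\]
\end{Lem}

\begin{Prop}\label{prop:marginals}
Given $\eta\in(0,1)$, one can compute in time $O(\log^2(N/\eta))$, with $(N/\eta)^{O(1)}$ processors, numbers $\hat p_e$ such that $\max_e|\hat p_e-p_e|\leq\eta$ with probability at least $1-\eta$.
\end{Prop}

\begin{proof}
All edges are treated in parallel. Fix an edge $e$ with endpoints $u$ and $s$, rescale $(w,y)$ so that $w_e=1$, and let $\delta=\eta/4$. If $y\geq1/\delta$, then $p_e\leq\delta$ by \eqref{eq:edge}, and we return $0$. Otherwise, define
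\[
y'=\max\Big(y,\frac{\delta}{n^2}\Big),\qquad \Lambda=\frac m\delta\Big(1+\frac n\delta\Big),\qquad w'_f=\min(w_f,\Lambda).
\]
Note that $w'_e=1$ and $y'\leq1/\delta$. By Lemma~\ref{lem:weights}, raising $y$ to $y'$ changes $p_e$ by at most $\delta$. After that, lowering one weight to $\Lambda$ changes it by at most
\[
\int_\Lambda^\infty\frac{1+ny'}{z^2}\,dz\leq\frac\delta m.
\]
So the edge probability $p'_e$ for $(w',y')$ satisfies $|p'_e-p_e|\leq2\delta$. By \eqref{eq:edge}, $p'_e=\Pb_{w',y'}(u\nc s)/y'$. It is therefore enough to estimate $\Pb_{w',y'}(u\nc s)$ within $2\kappa$, where $\kappa=\delta^2/n^2\leq\delta y'$.

For the new weights, $D'/y'\leq1+m\Lambda n^2/\delta$. Hence $T=\lceil2nD'/(y'\kappa)\rceil$ is polynomial in $N/\eta$. By Proposition~\ref{prop:walk} and Markov's inequality, the probability that $\tau\leq T$ and $\Gamma_\tau=\emptyset$ is within $\kappa/2$ of $\Pb_{w',y'}(u\nc s)$.

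We draw the $nT$ entries of the table in parallel, each with total variation error at most $\kappa/(2nT)$, and decide whether this event occurs using Theorem~\ref{thm:simulation}. We do this for $\lceil\kappa^{-2}\log(2m/\eta)\rceil$ independent tables in parallel. By Hoeffding's inequality, the empirical frequency is within $\kappa$ of its mean, except with probability at most $\eta/m$. A union bound over the edges concludes.
\end{proof}

In the rest of the section, we rescale so that $y=1$ and write $Z(w)=Z(w,1)$. It suffices to achieve errors $O(\eps)$, since $\eps$ can be divided by a constant.

\subsection{Counting}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
Let $\psi(t)=\log Z(e^tw)$. Then $\psi'(t)=\sum_ep_e(t\one)$, and $0\leq\psi''\leq m$ because $\Cov(X)\preceq I$. Choose an integer $1\leq A\leq N^{O(1)}$ with $e^{-A}\sum_ew_e\leq\eps$. Since $1\leq Z(w)\leq\prod_e(1+w_e)$ for all weights, $0\leq\psi(-A)\leq\eps$.

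Let $h=1/\lceil Am/\eps\rceil$. The Riemann sum $h\sum_{0\leq i<A/h}\psi'(-ih)$ is within $Amh\leq\eps$ of $\psi(0)-\psi(-A)$, hence within $2\eps$ of $\log Z(w)$. It has $N^{O(1)}$ terms. We estimate all of them in parallel by Proposition~\ref{prop:marginals}, with $\eta=\eps h/(Am)$. Before doing so, we round each weight $e^{-ih}w_e$ to a rational within a factor $e^{\pm\eta/\sqrt m}$. By \eqref{eq:lipschitz}, this changes each edge probability by at most $\eta$.

With probability at least $1-\eps$ all estimates succeed, and we obtain $\log Z(w)$ within $O(\eps)$. We return its exponential.
\end{proof}

\subsection{Sampling}

We use Eldan's stochastic localization \cite{Eldan}, in the formulation of \cite{ElAlaouiMontanari}, and solve its equation by Picard iteration as in \cite{AHLVXY,ACV}.

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
\emph{First step: a diffusion which reveals the forest.} Let $X$ have law $\Pb_{w,1}$, let $B$ be an independent Brownian motion in $\R^E$, and put
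\[
\Theta_t=t\big(X-\tfrac12\one\big)+B_t,\qquad b(\theta)=p(\theta)-\tfrac12\one.
\]
The norm of $x-\frac12\one$ is the same for all $x\in\{0,1\}^E$. By Bayes' formula, the law of $X$ given $(\Theta_r)_{r\leq t}$ is therefore proportional to $\Pb_{w,1}(x)\,e^{\langle\Theta_t,x\rangle}$, and its mean is $p(\Theta_t)$. It follows that
\begin{equation}\label{eq:sde}
W_t=\Theta_t-\int_0^tb(\Theta_r)\,dr
\end{equation}
is a continuous martingale in the filtration of $\Theta$. It has the same brackets as $B$, so it is a Brownian motion by L\'evy's theorem.

Let $H=\lceil32\log(2m/\eps)\rceil$. With probability at least $1-2me^{-H/32}\geq1-\eps$, every coordinate of $B_H$ is less than $H/4$ in absolute value. On this event, any vector within distance $1$ of $\Theta_H$ is positive exactly on the edges of the forest. It remains to compute such a vector from $W$.

\emph{Second step: the algorithm.} Let $\alpha=e^{-H}/2$ and $\eta=\alpha/(4H)$. Choose a step $h$, with $1/h$ a perfect square, such that $2H\sqrt{mh}\leq\eps\alpha/2$. Since $e^H=N^{O(1)}$, the numbers $1/\eta$ and $1/h$ can be taken polynomial in $N$. Put $t_i=ih$ for $0\leq i\leq H/h$.

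We generate vectors $\hat W_i$ which can be coupled with $W$ so that $\max_i|\hat W_i-W_{t_i}|\leq\eta$ with probability at least $1-\eps$. For this, we replace each coordinate of each Brownian increment by a normalized sum of $K$ random signs. The central limit theorem holds in $L^1$-Wasserstein distance with error $O(K^{-1/2})$, so a polynomial $K$ is enough. We then iterate
\[
\theta^{(0)}_i=\hat W_i,\qquad \theta^{(j+1)}_i=\hat W_i+h\sum_{l<i}\hat b\big(\theta^{(j)}_l\big),\qquad 0\leq j<J=8H,
\]
and return the set of edges on which $\theta^{(J)}_{H/h}$ is positive.

Here $\hat b(\theta)$ is an estimate of $b(\theta)$, obtained from Proposition~\ref{prop:marginals} with fresh random bits after rounding the weights. There are $N^{O(1)}$ calls, each on an input of length $N^{O(1)}$. We can therefore ensure that, with probability at least $1-\eps$, all of them have Euclidean error at most $\eta$. The calls of one iteration are made in parallel, so the total time is $O(J\log^2N)=O(\log^3N)$.

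\emph{Third step: the error.} Let $\Delta=\int_0^H|\Theta_t-\Theta_{h\lfloor t/h\rfloor}|\,dt$. Then $\E[\Delta]\leq2H\sqrt{mh}$, so $\Delta\leq\alpha/2$ with probability at least $1-\eps$. We work on the intersection of the four good events introduced so far.

Let $\rho^{(j)}_i=|\theta^{(j)}_i-\Theta_{t_i}|$. Since $|b|\leq\sqrt m/2$, we have $\rho^{(0)}_i\leq H\sqrt m$. By \eqref{eq:lipschitz} and \eqref{eq:sde},
\[
\rho^{(j+1)}_i\leq\eta+H\eta+\Delta+h\sum_{l<i}\rho^{(j)}_l\leq\alpha+h\sum_{l<i}\rho^{(j)}_l.
\]
A left Riemann sum of a non-decreasing function is at most its integral. Induction on $j$ thus gives
\[
\rho^{(j)}_i\leq\alpha e^{t_i}+H\sqrt m\,\frac{t_i^{\,j}}{j!}.
\]
For $t_i=H$ and $j=J$, the first term equals $1/2$. The second is at most $1/2$, because $H^J/J!\leq(e/8)^{8H}\leq e^{-8H}$ and $\sqrt m\leq e^H$. So the output equals the forest encoded by $X$ with probability at least $1-4\eps$.
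\end{proof}

\section{Application to forests of fixed size and to reliability}\label{sec:applications}

\subsection{Forests of fixed size}

\begin{proof}[Proof of Corollary~\ref{cor:fixed}]
Let $r\leq n-1$ be the largest size of a forest. We may assume that $r\geq1$. With $a_i$ as in Theorem~\ref{thm:logconcave}, let
\[
P_t=\Pb_{e^tw,1}(|F|=j)=\frac{a_je^{tj}}{Z(e^tw)}.
\]
Put $t^*=\log(a_j/a_{j+1})$ if $j<r$, and $t^*=\log(a_{r-1}/a_r)$ if $j=r$. By log-concavity, $a_je^{t^*j}$ is the largest of the $r+1$ numbers $a_ie^{t^*i}$, so $P_{t^*}\geq1/n$. Moreover $|\frac{d}{dt}\log P_t|\leq n$, and $|t^*|$ is at most an explicit polynomial in $N$. Hence a known grid of mesh $1/n$ and polynomial size contains a point $t$ with $P_t\geq1/(3n)$.

At every point of the grid we draw polynomially many independent forests in parallel by Theorem~\ref{thm:main}(ii), with total variation errors summing to at most $\eps$. Up to this error, we may treat the samples as exact.

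Conditioned on having $j$ edges, a sample has the required law, whatever the value of $t$. We return the first sample with $j$ edges, which exists with probability at least $1-\eps$.

With the same probability, the empirical frequencies estimate all the $P_t$ within $\eps/(100n)$. At the point $t$ with the largest frequency, this gives $P_t$ with relative error $O(\eps)$. Combining it with Theorem~\ref{thm:main}(i) gives $a_j=e^{-tj}P_t\,Z(e^tw)$.

Finally, for unit weights, $T_G(1,1)=a_r$ and $T_G(x,1)=(x-1)^{r-n}Z(\one,x-1)$ when $x>1$.
\end{proof}

\subsection{Planar reliability}

\begin{proof}[Proof of Corollary~\ref{cor:reliability}]
A planar embedding of $G$, and hence its dual $G^\star$, can be computed within our bounds \cite{RamachandranReif}. The minimal cuts of $G$ are the cycles of $G^\star$. So removing a set of edges leaves $G$ connected if and only if the dual edges form a forest of $G^\star$.

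Give the edge dual to $e$ the weight $w_{e^\star}=q_e/(1-q_e)$. The reliability is then
\[
Z_{G^\star}(w,1)\prod_{e\in E}(1-q_e).
\]
Conditioned on connectivity, the duals of the failed edges have law $\Pb_{w,1}$ on $G^\star$. Both claims follow from Theorem~\ref{thm:main}.
\end{proof}

\appendix

\section{Weights of very different sizes}\label{app:weights}

\begin{proof}[Proof of Lemma~\ref{lem:weights}]
Let $\pi$ be the partition of $V$ into the trees of $F$. Given $\pi$, the forest is a union of independent weighted spanning trees of the subgraphs induced by the blocks. Let $c(\pi)$ be the total weight of the edges joining different blocks. By \eqref{eq:edge},
\begin{equation}\label{eq:cut}
\E[c(\pi)]=y\sum_{e\in E}p_e\leq ny.
\end{equation}

Let $C$ be the effective conductance in $G$ between the endpoints of $e$, so that $C\geq w_e$. We claim that
\begin{equation}\label{eq:conditional}
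\Big|\Pb(e\in F\mid\pi)-\frac{w_e}{C}\Big|\leq\frac{c(\pi)}{w_e}.
\end{equation}
If $e$ joins two blocks, the right-hand side is at least $1$ and there is nothing to prove. Otherwise, Theorem~\ref{thm:transfer} gives $\Pb(e\in F\mid\pi)=w_e/C_\pi$, where $C_\pi\geq w_e$ is the effective conductance inside the block of $e$.

By Rayleigh's monotonicity principle, $C_\pi\leq C$. Conversely, take the harmonic potential in that block with values $0$ and $1$ at the endpoints of $e$, and extend it by $0$ to the other blocks. It takes values in $[0,1]$, so Dirichlet's principle gives $C\leq C_\pi+c(\pi)$. Hence
\[
0\leq\frac{w_e}{C_\pi}-\frac{w_e}{C}\leq\frac{w_e\,c(\pi)}{C_\pi C}\leq\frac{c(\pi)}{w_e},
\]
which proves \eqref{eq:conditional}.

For any function $\varphi$ of $\pi$ with values in $[0,1]$, Equations~\eqref{eq:cut} and \eqref{eq:conditional} yield
\begin{equation}\label{eq:cov:partition}
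|\Cov(X_e,\varphi)|=\Big|\E\Big[\Big(\Pb(e\in F\mid\pi)-\frac{w_e}{C}\Big)\big(\varphi-\E[\varphi]\big)\Big]\Big|\leq\frac{ny}{w_e}.
\end{equation}
Since $y\,\partial p_e/\partial y=\Cov(X_e,k(F))$, the choice $\varphi=k(F)/n$ proves the first bound.

For the second bound, write
\[
w_f\frac{\partial p_e}{\partial w_f}=\Cov(X_e,X_f)=\E\big[\Cov(X_e,X_f\mid\pi)\big]+\Cov\big(X_f,\Pb(e\in F\mid\pi)\big).
\]
The last term is at most $ny/w_f$ in absolute value, by \eqref{eq:cov:partition} applied to the edge $f$. The conditional covariance vanishes unless $e$ and $f$ lie inside the same block. In that case it equals $-w_ew_fY(e,f)^2$ by Theorem~\ref{thm:transfer}, and the maximum principle gives $|Y(e,f)|\leq|Y(f,f)|\leq1/w_f$. Its absolute value is therefore at most $w_e/w_f$. Adding the two terms and dividing by $w_f$ concludes the proof.
\end{proof}

\end{document}
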